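\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=.9in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\newtheorem{corl}[thml]{Corollary}
\newtheorem{condl}{Condition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
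\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\gal}{\mathscr{G}}
\newcommand{\galh}{\mathscr{H}}
\newcommand{\la}{\lambda}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\norm}{\mathrm{N}}
\newcommand{\cen}{\mathrm{C}}
\newcommand{\zen}{\mathrm{Z}}
\DeclareMathOperator{\irr}{Irr}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}

\title[The inductive McKay--Navarro conditions]{The inductive McKay--Navarro conditions for groups of Lie type and odd primes}
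\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the inductive McKay--Navarro (Galois--McKay) conditions of Navarro--Sp\"ath--Vallejo for the quasisimple groups of Lie type of simply connected type defined over $\mathbb{F}_q$, for every odd prime not dividing $q$. There is no restriction on the root system or on the order of $q$ modulo the prime, and we obtain the extension part of the conditions as well as the equivariant bijection. The bijection comes from a braid group action on the cohomology of a Deligne--Lusztig variety.

\vspace{0.25cm}
\noindent\textit{Mathematics Classification Number:} 20C15, 20C33
\end{abstract}

\section{Introduction}

Let $X$ be a finite group, $\ell$ a prime, and $P$ a Sylow $\ell$-subgroup of $X$. Write $\irr_{\ell'}(X)$ for the set of irreducible characters of degree prime to $\ell$. The McKay conjecture, now a theorem of Cabanes and Sp\"ath \cite{CS26}, states that $|\irr_{\ell'}(X)|=|\irr_{\ell'}(\norm_X(P))|$. Navarro \cite{Nav04} predicted that these two sets can be matched compatibly with the group $\galh_\ell$ of Galois automorphisms that act on all $\ell'$-roots of unity as a fixed power of $\xi\mapsto\xi^\ell$. Navarro, Sp\"ath and Vallejo \cite[Definition 3.1]{NSV20} reduced this prediction to the following statement for the universal covering groups $G$ of the nonabelian simple groups.

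\begin{condl}\label{cond}
Let $P$ be a Sylow $\ell$-subgroup of $G$ and $A=\aut(G)_P$.
\begin{enumerate}[label=(\alph*)]
\item There are an $A$-stable subgroup $M$ with $\norm_G(P)\leqslant M<G$ and an $A\times\galh_\ell$-equivariant bijection $\Omega\colon\irr_{\ell'}(G)\to\irr_{\ell'}(M)$ preserving the underlying characters of $\zen(G)$.
\item For every $\chi\in\irr_{\ell'}(G)$, we have
$(G\rtimes A_{\chi^{\galh_\ell}},G,\chi)_{\galh_\ell}\geq_c(M\rtimes A_{\chi^{\galh_\ell}},M,\Omega(\chi))_{\galh_\ell}$.
\end{enumerate}
\end{condl}

The relation in (b) is recalled in Section \ref{sec:linked}. For groups of Lie type over $\mathbb{F}_q$, Schaeffer Fry \cite{SF22} proved part (a) for $\ell=2$ and for odd $\ell$ dividing $q-1$, excluding type $\mathsf A$ and some further cases. Both parts have since been established for $\ell=2$ \cite{RSF25a}, in the defining characteristic \cite{Ruh21,Joh22}, and for the Suzuki and Ree groups \cite{Joh}. For odd $\ell\nmid q$, Ruhstorfer, Schaeffer Fry, Sp\"ath and Taylor \cite{RSST25} proved part (a) in type $\mathsf A$ and both parts for unipotent characters, and Ruhstorfer \cite{Ruh26} has treated type $\mathsf C$. For the subgroup of $\galh_\ell$ relevant to the Isaacs--Navarro conjecture, see \cite{RSF25b}. Our main result covers all types and all odd non-defining primes.

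\begin{thml}\label{thm:main}
Let $\bG$ be a simple algebraic group of simply connected type, with a Frobenius endomorphism $F$ defining it over $\mathbb{F}_q$, and assume that $G=\bG^F$ is quasisimple. Let $\ell\nmid q$ be an odd prime dividing $|G|$. Then both parts of Condition \ref{cond} hold for $G$ and $\ell$.
\end{thml}

If $d$ is the order of $q$ modulo $\ell$, then $M$ is the normalizer $N$ of a Sylow $d$-torus, apart from three families with $\ell=3$, where $M=\norm_G(P)$. Together with \cite{RSF25a,Ruh21,Joh22,Joh}, Theorem \ref{thm:main} gives the following.

\begin{corl}
Let $S$ be a nonabelian simple group whose universal covering group is $\bG^F$, for a simple simply connected group $\bG$ and a Steinberg endomorphism $F$. Then $S$ satisfies the inductive McKay--Navarro conditions for every prime.
\end{corl}

This falls short of the McKay--Navarro conjecture itself. We do not treat the alternating groups, the sporadic groups, the Tits group, or the finitely many exceptional covering groups.

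Rather than computing the Galois action on the two sides, we use a Deligne--Lusztig variety $Y$, whose cohomology is defined over $\Q_\ell$. It carries an action of $G\times\wh N$, where $\wh N$ is an extension of $N$ by a pure braid group. These varieties and actions are due to Brou\'e--Michel \cite{BM97} and Digne--Michel \cite{DM14}. The main geometric step is the following.

\begin{thml}\label{thm:end}
In the situation of Theorem \ref{thm:main}, the algebra $\End_G\big(\bigoplus_iH^i_c(Y,\ov\Q_\ell)\big)$ has dimension $|N|$ and is spanned by $\wh N$. In particular, distinct cohomology groups have no common constituent.
\end{thml}

Statements of this kind were conjectured in \cite{BM97,DM14}. Eteve \cite{Ete26} has recently proved disjointness for the varieties attached to roots of the full twist, and we claim no priority for that assertion. We need the exact dimension, in the parabolic case and for all characters of the Levi subgroup, and we give a proof that does not use \cite{Ete26}. It relies on the description of Deligne--Lusztig theory by categorical traces (see \cite{GRV26}). It also borrows from Picard--Lefschetz theory the idea of mutating an exceptional collection as critical values move (see \cite{Dub98}).

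The paper is organized as follows. Section \ref{sec:prelim} fixes notation and reformulates Condition \ref{cond}. Section \ref{sec:variety} introduces $Y$ and computes traces modulo $\ell$, and Section \ref{sec:end} proves Theorem \ref{thm:end}. In Section \ref{sec:hecke}, we join the resulting representations of $\wh N$ to those of $N$ by an $\ell$-adic family. Theorem \ref{thm:main} is proved in Section \ref{sec:bij}, except for the three families, which are handled in Section \ref{sec:three}.

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Basic Notation}

Throughout, $\ell\nmid q$ is an odd prime and $d$ is the order of $q$ modulo $\ell$. We put $\zeta=e^{2\pi i/d}$ and $m=\operatorname{lcm}(2,d)$, so that $m\mid\ell-1$. We fix a finite Galois extension $K$ of $\Q_\ell$ that splits the finitely many finite groups we shall meet. It has valuation ring $\cO$, maximal ideal $\fm$, residue field $k$, and Galois group $\gal$. We regard characters as $K$-valued, so that $\gal$ acts on them as $\galh_\ell$ does. We write $V_\chi$ for a $K$-module affording $\chi$, and $\ad(g)$ for conjugation by $g$.

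\subsection{The Inductive Conditions}\label{sec:linked}

Let $\psi=\Omega(\chi)$. By \cite[Definition 1.5]{NSV20}, Condition \ref{cond}(b) asks for projective representations $\cP$ of $G\rtimes A_\chi$ and $\cP'$ of $M\rtimes A_\chi$, associated with $\chi$ and $\psi$. They must have entries in $\Q^{\mathrm{ab}}$ and factor sets with values in the roots of unity, and must satisfy three requirements:
\begin{itemize}
\item the factor sets agree on $M\rtimes A_\chi$;
\item $\cP$ and $\cP'$ give the same scalars on the centralizer of $G$;
\item for $\alpha\in((M\rtimes A)\times\galh_\ell)_\psi$, the functions defined by $\cP^\alpha\sim\mu_\alpha\cP$ and $\cP'^\alpha\sim\mu'_\alpha\cP'$ agree on $M\rtimes A_\chi$.
\end{itemize}

Let $A'\leqslant\aut(G)$ stabilize a subgroup $M$. We say that $\chi\in\irr(G)$ and $\psi\in\irr(M)$ are \emph{linked under $A'$} if they have the same stabilizer $\Sigma$ in $A'\times\gal$, and $\Sigma$ acts on $V_\chi\otimes V_\psi^*$ in such a way that
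\begin{enumerate}[label=(\roman*)]
\item $(a,\sigma)$ acts $\sigma$-semilinearly and conjugates the action of $(g,n)\in G\times M$ into that of $(a(g),a(n))$;
\item if $n\in M$ and $\ad(n)\in A'$, then $\ad(n)$ acts as $(n,n)$.
\end{enumerate}

\begin{lemma}\label{lem:linked}
Let $\norm_G(P)\leqslant M<G$ be $A$-stable, and let $\Omega\colon\irr_{\ell'}(G)\to\irr_{\ell'}(M)$ be an $A\times\gal$-equivariant bijection. If every $\chi$ is linked to $\Omega(\chi)$ under $A$, then Condition \ref{cond} holds.
\end{lemma}

\begin{proof}
Applying (ii) to $\zen(G)$ gives the assertion on central characters. Now extend scalars to $\ov\Q_\ell$ and choose $\cP$ over $\Q^{\mathrm{ab}}$, with a factor set of roots of unity (see \cite[\S1]{NSV20}). By (i), the group $M\rtimes A_\chi$ acts linearly on $V_\chi\otimes V_\psi^*$, with $M$ acting diagonally. By Schur's lemma, this representation is $\cP\otimes\cP'^*$ for a unique projective representation $\cP'$ associated with $\psi$.

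The factor sets therefore agree. In particular $\cP'$ lifts to a finite group, so it may be written over $\Q^{\mathrm{ab}}$. The centralizer of $G$ consists of elements $n\cdot\ad(n)^{-1}$ with $n\in\norm_G(P)$. These act trivially by (ii), so the scalars agree. Finally, each $\alpha$ acts on $V_\chi\otimes V_\psi^*$ as a tensor product of two semilinear intertwiners, and this operator carries $\cP\otimes\cP'^*$ to its twist by $\alpha$. Hence $\mu_\alpha=\mu'_\alpha$.
\end{proof}

\subsection{Sylow Tori and Relevant Subgroups}\label{sec:tori}

Until the end of Section \ref{sec:end}, we allow $\bG$ to be any connected reductive group with simply connected derived subgroup $\bG'$. Let $\bS$ be a Sylow $d$-torus of $(\bG,F)$, and put
\[\bL=\cen_\bG(\bS),\qquad L=\bL^F,\qquad N=\norm_G(\bS),\qquad W=N/L.\]
Fix an $F$-stable maximal torus $\bT$ in an $F$-stable Borel subgroup $\bB_L=\bT\sU$ of $\bL$. Let $\bW_L\leqslant\bW$ be the Weyl groups of $\bL$ and $\bG$. On the complexification $\ft$ of the cocharacter lattice of $\bT$, the map $F$ acts as $q\phi$, with $\phi$ of finite order. Let $V\subseteq\ft$ be the $\zeta$-eigenspace of $\phi$.

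We use the following facts from \cite{BM92,LS99}. All Sylow $d$-tori are $G$-conjugate. The group $W$ acts faithfully on $V$ as a reflection group defined over $\Q(\zeta)$, and $W\neq1$ unless $\bS$ is central. The roots vanishing on $V$ are those of $\bL$. The kernels in $V$ of the other roots will be called \emph{the hyperplanes}, and $W$ acts freely on their complement $V^\circ$.

The roots vanishing on a hyperplane $H$ define an $F$-stable Levi subgroup $\bL_H\geqslant\bL$. The polynomial $\Phi_d$ divides the order polynomial of $\bL_H'$ exactly once. Put $L_H=\bL_H^F$ and $N_H=N\cap\bL_H$. Then $W_H=N_H/L$ is the pointwise stabilizer of $H$ in $W$, and it is nontrivial and cyclic of order dividing $m$.

\begin{lemma}\label{lem:D}
Let $D$ be the Sylow $\ell$-subgroup of $\zen^\circ(\bL)^F$.
\begin{enumerate}[label=(\alph*)]
\item $L=D\times L_0$ for an $\ell'$-group $L_0$.
\item The group $D\cap\bL_H'$ is nontrivial and cyclic, and every $1\neq w\in W_H$ acts on it fixed-point-freely.
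\item No root outside $\bL$ is trivial on $D$.
\item If $\bG$ is semisimple, then every linear character of $N$ has order prime to $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a simply connected semisimple group, the $\ell$-rank of the group of fixed points equals the multiplicity of $\Phi_d$ in the order polynomial \cite[Theorem 4.10.3]{GLS}. So $\bL'^F$ is an $\ell'$-group and $D$ is a central Sylow subgroup of $L$. This gives (a).

Likewise $D\cap\bL_H'$ is cyclic. The cocharacter lattice of $(\bS\cap\bL_H')^\circ$ has rank one over $\Z[\phi]\cong\Z[\zeta]$, and $W_H$ acts on it faithfully by roots of unity. These remain distinct modulo the prime $(\ell,q\phi-1)$. Hence the $\ell'$-group $W_H$ acts faithfully on $D\cap\bL_H'$, which gives (b).

Suppose that a root outside $\bL$, with kernel $H$, is trivial on $D$. Then $\bS$ is a noncentral Sylow $d$-torus of $\cen^\circ_{\bL_H}(D)$, so some $1\neq w\in W_H$ centralizes $D$. This contradicts (b) and proves (c).

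In (d), the coroots span the cocharacter lattice, which maps naturally onto $\bT^F$. So $D$ is generated by the groups $D\cap\bL_H'$, and these lie in $[N,N]$ by (b). Since $L_0$ is an $\ell'$-group and $W$ is generated by the $\ell'$-groups $W_H$, the claim follows.
\end{proof}

Until Section \ref{sec:three} we will use the following property:
\begin{equation}\label{eq:ext}
\text{every $\la\in\irr(L)$ extends to a character $\Lambda$ of its inertia group $N_\la$.}
\end{equation}
It holds for simple simply connected $\bG$ by work of Sp\"ath \cite{Sp09,Sp10}. It holds for each $\bL_H$ because $W_H$ is cyclic. We write $W_\la=N_\la/L$.

When $\bG$ is simple and $G$ is quasisimple, consider the group of abstract automorphisms of $\bG$ generated by the bijective endomorphisms commuting with $F$. It maps onto $\aut(G)$ with kernel $\langle F\rangle$ \cite[\S2.5]{GLS}. Let $\Gamma$ be the stabilizer of $\bS$ in this group, and let $\ov\Gamma=\Gamma/\langle F\rangle\leqslant\aut(G)$. The group $\Gamma$ acts linearly on $V$ and permutes the hyperplanes.

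\section{The Variety $Y$ and the Braid Group}\label{sec:variety}

For $x\in\ft$, let $\bP_x\geqslant\bT$ be the parabolic subgroup whose roots satisfy $\re\alpha(x)\geq0$, and let $\bU_x$ be its unipotent radical. Now let $x\in V$ and write $\bU_\theta=\bU_{e^{i\theta}x}$, so that $F(\bU_\theta)=\bU_{\theta+2\pi/d}$. Call $\theta\in\mathbb{R}$ \emph{generic} if $\re\alpha(e^{i\theta}x)\neq0$ for all roots with $\alpha(x)\ne0$. Let $Y_x$ be the set of families $\xi_\theta\in\bG/\bU_\theta$, indexed by the generic $\theta$, such that
\[\xi_\theta^{-1}\xi_{\theta'}=\bU_\theta\bU_{\theta'}\ \text{ for }|\theta-\theta'|<\pi,\qquad F(\xi_\theta)=\xi_{\theta+2\pi/d}.\]

If $\theta<\theta'<\theta''<\theta+\pi$, then each root changes sign at most once on $[\theta,\theta'']$. Hence
\[\bU_\theta\cap\bU_{\theta''}\leqslant\bU_{\theta'}=(\bU_{\theta'}\cap\bU_\theta)(\bU_{\theta'}\cap\bU_{\theta''}).\]
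It follows that $\bU_\theta\bU_{\theta'}\bU_{\theta''}=\bU_\theta\bU_{\theta''}$, and that $\xi_\theta,\xi_{\theta''}$ determine a unique intermediate $\xi_{\theta'}$. Choose generic $\theta_0<\dots<\theta_r=\theta_0+2\pi/d$ with gaps less than $\pi$, and abbreviate $\bU_j=\bU_{\theta_j}$. Then $Y_x$ is the quasi-projective variety
\[\{(\xi_0,\dots,\xi_r)\in\textstyle\prod_j\bG/\bU_j\ \mid\ \xi_j^{-1}\xi_{j+1}=\bU_j\bU_{j+1},\ \xi_r=F(\xi_0)\}.\]
Refining the subdivision gives an isomorphic variety, and moving $\theta_0$ gives a morphism that becomes invertible once Frobenius is inverted. We therefore regard $Y_x$ as a perfect scheme, which does not affect its cohomology. For $d\geq2$ it is a parabolic Deligne--Lusztig variety, and for $d=1$ it is the variety attached to the full twist.

For $x\in V^\circ$ and $x'$ near $x$, the same $\theta_j$ give the same groups $\bU_j$. This identifies $Y_{x'}$ with $Y_x$, independently of the subdivision. So the $Y_x$ form a local system on $V^\circ$. Fix a base point $x\in V^\circ$ and put
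\[Y=Y_x,\qquad\HH=\bigoplus_iH^i_c(Y,\Q_\ell)\otimes K.\]

Let $\wh N$ be the group of pairs $\hat n=(n,\gamma)$, where $n\in N$ and $\gamma$ is a homotopy class of paths in $V^\circ$ from $x$ to $nx$. The element $\hat n$ acts on $Y$ by $\xi\mapsto\xi n^{-1}$ followed by transport back along $\gamma$. This commutes with left translation by $G$. Constant paths embed $L$ in $\wh N$, with quotient $\pi_1(V^\circ/W)$.

When $\Gamma$ is defined, we form $\wh\Gamma$ in the same way. It acts on $Y$ through $\xi\mapsto a(\xi)$, and it acts compatibly on $G\times\wh N$. Let $\wh F\in\wh\Gamma$ consist of $F$ and the path from $x$ to $q\zeta x$ that rotates through $2\pi/d$. This element is central, and it acts trivially on $G\times\wh N$. Transport along a rotation simply shifts the index $\theta$. Hence
\begin{equation}\label{eq:inner}
\wh F\text{ acts trivially on }Y,\qquad \ad(\hat n)\in\wh\Gamma\text{ acts on $Y$ as }(n,\hat n)\in G\times\wh N.
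\end{equation}

Let $H$ be a hyperplane, and let $Y^H$ and $\wh N_H$ be the objects just defined, formed for $\bL_H$ in place of $\bG$. Then $\wh N_H/L\cong\Z$. Moving $x$ close to a general point $x_H\in H$ gives a homomorphism $\wh N_H\to\wh N$, well defined up to conjugacy. For such $x$, multiplication of families gives
\begin{equation}\label{eq:trans}
Y_{x_H}\times_{L_H}Y^H\ \cong\ Y.
\end{equation}
This is the usual transitivity argument. Given $\xi\in Y$, a lift $\eta_0$ of $\xi_0\bP_{e^{i\theta_0}x_H}$ determines lifts $\eta_1,\dots,\eta_r$ in the required relative positions. By Lang's theorem in $\bL_H$ we can arrange $\eta_r=F(\eta_0)$, uniquely up to $L_H$. The map \eqref{eq:trans} is compatible with moving $x$ around $x_H$ and with right translation by $N_H$. So $\wh N_H$ acts through the second factor.

For $\la\in\irr(L)$, let $\wh N_\la$ be the preimage of $N_\la$, and put
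\[\fB_\la=\wh N_\la/L=\pi_1(V^\circ/W_\la),\qquad\HH_\la=\Hom_L(V_\Lambda,\HH).\]
Then $\HH_\la$ is a graded $G\times\fB_\la$-module. For $b\in\fB_\la$, let $\tau(b)$ be the alternating trace of $b$ on $\HH_\la$, divided by $[G:L]\la(1)$.

\begin{proposition}\label{prop:trace}
We have $\tau(b)\in\cO$. Modulo $\fm$, it equals $1$ if $b$ has trivial image in $W_\la$, and $0$ otherwise.
\end{proposition}

\begin{proof}
The families $(g\bU_\theta)_\theta$ with $g\in G$ form a finite subset $Y_0\cong G$ of $Y$. On it, $\wh N$ acts through right translation by $N$. As $KG$ is free over $KN$, the contribution of $Y_0$ to $\tau(b)$ is exactly $1$ or $0$, as in the statement. We must show that $Y_1=Y\setminus Y_0$ contributes an element of $\fm$.

Write $\la=\nu\times\la_0$ with $\nu\in\irr(D)$ and $\la_0\in\irr(L_0)$, and let $P$ be a Sylow $\ell$-subgroup of $G$. Each of $P$ and $D$ acts freely on $Y$. The character $\nu$ defines a rank one $\cO$-local system $\mathcal T$ on $Y_1/D$, whose cohomology is the $\nu$-isotypic part of that of $Y_1$. Since $|L_0|$ and $\la(1)$ are units, averaging over $L_0$ reduces us to the following claim: each $\hat n\in\wh N_\la$ has trace in $\ell[P:D]\cO$ on $R\Gamma_c(Y_1/D,\mathcal T)$.

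Let $Q\leqslant P$ be the stabilizer of the image in $Y/D$ of a point $(g_j\bU_j)_j$. Then there is an injective homomorphism $z\colon Q\to D$ with $ug_j\bU_j=g_jz(u)\bU_j$ for $u\in Q$. Suppose that $z$ is onto. The complements to $\bU_j$ in $D\bU_j$ are conjugate, so we may choose the $g_j$ with $g_j^{-1}ug_j=z(u)$. Then $g_j^{-1}g_{j+1}\in\bU_j\bU_{j+1}$ centralizes $D$, and so is trivial by Lemma \ref{lem:D}(c). The same applies to $g_r^{-1}F(g_0)\in\bU_r$. Thus the point lies in $Y_0$. Consequently $|Q|<|D|$ at all points of $Y_1/D$.

Partition $Y_1/D$ according to the pair $(Q,\mu)$, where $\mu$ is the character of $Q$ on the stalk of $\mathcal T$. Since $\hat n$ commutes with $P$, it stabilizes each piece and has the same trace on $P$-conjugate pieces. If $P_1$ is the stabilizer of a piece, then $P_1/Q$ acts freely on it. As in \cite[3.5]{DL76}, the cohomology of the piece is therefore a perfect complex over the local ring $\cO P_1\otimes_{\cO Q}\cO_\mu$. An endomorphism of a free module over this twisted group algebra has $\cO$-trace divisible by $[P_1:Q]$. So each $P$-orbit of pieces contributes a multiple of $[P:Q]$, which is divisible by $\ell[P:D]$.
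\end{proof}

\section{Exceptional Collections and the Endomorphism Algebra}\label{sec:end}

In this section the coefficients are $\ov\Q_\ell$. We only count total dimensions, so we ignore shifts and Tate twists. Fix a $\bW\langle\phi\rangle$-invariant scalar product on the real part of $\ft$, and extend it bilinearly. For $v\in\bW$ and $x,y\in\ft$, put
\[c_v(x,y)=\langle x,vy\rangle.\]

\subsection{A Flat Family of Exceptional Collections}

Fix a Kummer local system $\cL$ on $\bT$. For $x,y\in\ft$ with regular real parts, let $\cC(x,y)$ be the dg category of constructible complexes on $\bU_x\backslash\bG/\bU_y$ that are $(\bT,\cL)$-equivariant on the right. We use two standard facts (see \cite[\S2]{BBM04} and \cite[\S3]{LY20}).
\begin{enumerate}[label=(C\arabic*)]
\item The extensions by zero $\Delta_v$ from the cells $\bU_xv\bP_y$ form a full exceptional collection. We have $R\Hom(\Delta_v,\Delta_w)=0$ unless the cell of $v$ lies in the closure of the cell of $w$.
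\item When $\re x$ or $\re y$ moves to an adjacent chamber, $!$-averaging over the new unipotent radical is an equivalence. These functors compose along minimal galleries, and the left and right ones commute. On the right, the inverse equivalence is convolution with the Verdier dual of a standard kernel.
\end{enumerate}
By (C2) and \cite{Del97}, the categories $\cC(x,y)$ form a local system on $\ft^{\mathrm{reg}}\times\ft^{\mathrm{reg}}$, with transport functors defined up to isomorphism. Our convention is to apply $!$-averaging when $\alpha(x)$ or $\alpha(y)$ crosses the imaginary axis clockwise. A counterclockwise crossing gives the inverse of the averaging in the opposite direction.

Suppose that the cell of $v$ lies in the closure of the cell of $w$, and let $x',y'$ be real points in the closures of the chambers of $\re x,\re y$. Then
\begin{equation}\label{eq:bruhat}
c_v(x',y')\geq c_w(x',y'),\quad\text{with equality only if } w\in\bW_{x'}v\bW_{y'}.
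\end{equation}
Indeed, a step $v\mapsto s_\alpha v$ in a Bruhat chain lowers $c_v$ by a positive multiple of $\alpha(x')\alpha(vy')\geq0$.

Let $Z\subseteq\ft^{\mathrm{reg}}\times\ft^{\mathrm{reg}}$ be the set where the $c_v$ are pairwise distinct. Over $z\in Z$, consider the full exceptional collections $(E_v)_{v\in\bW}$ in $\cC(z)$, ordered by decreasing $\re c_v(z)$. Along a path in $Z$, we apply the transport functors and also mutate. When two adjacent points $c_v,c_w$ change order clockwise, the pair $(E_v,E_w)$ is replaced by its left mutation $(\mathrm L_{E_v}E_w,E_v)$. Labels follow the points, and a counterclockwise exchange gives the inverse operation. Mutations satisfy the braid relations \cite{Bon89} and commute with equivalences. So we obtain a local system of sets on $Z$.

\begin{proposition}\label{prop:flat}
This local system has a unique flat section $(E_v(z))_v$ with $E_v(z)=\Delta_v$ at all real points $z\in Z$.
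\end{proposition}

\begin{proof}
The complement of $Z$ is a hypersurface defined over $\mathbb{R}$. We first check that the standard collections correspond to one another along a small semicircular detour around a general real point $(x,y)$ of this hypersurface.

Suppose that $x$ and $y$ are both regular. Then the transport is trivial. By \eqref{eq:bruhat}, objects with equal values $c_v$ are mutually orthogonal, so the mutations merely permute them.

Suppose instead that $\alpha(x)=0$, and let $s=s_\alpha$. The only points that change order are the pairs $c_v,c_{sv}$ with $\alpha(vy)>0$, and $c_v-c_{sv}$ is a positive multiple of $\alpha(x)$. We may assume that $\alpha(x)$ passes clockwise from positive to negative values. Averaging takes $\langle\Delta_v,\Delta_{sv}\rangle$ to the corresponding subcategory $\langle\Delta_{sv},\Delta_v\rangle$ for the new chamber. It takes the old $\Delta_v$, which lives on the smaller of the two cells, to the new $\Delta_v$. One member of an exceptional pair, with its position, determines the other inside the subcategory they generate. So the mutated pair is the new standard pair. The case $\alpha(y)=0$ is symmetric.

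It remains to see that real paths with such detours generate $\pi_1(Z)$. On a real line $t\mapsto(x+tx_1,y+ty_1)$, each difference $c_v-c_w$ is a quadratic polynomial in $t$. For general $x,y,x_1$ and small $y_1$, all these polynomials have real roots. This is a nonempty open set of real lines, so it contains a line that is general in the Zariski topology. By Zariski's theorem, the fundamental group of the intersection of the complexified line with $Z$ maps onto $\pi_1(Z)$. That intersection is the complement of finitely many real points, so we are done.
\end{proof}

By uniqueness, the sections for the various $\cL$ are compatible with $F$ and with left and right translation by $\norm_\bG(\bT)$, after the evident relabeling.

Let $\fa=\ft^{\bW_L}$, and let $\fa^\circ\supseteq V^\circ$ be the set of points with stabilizer exactly $\bW_L$. For $z\in\fa^\circ\times\fa^\circ$, the value $c_v(z)$ depends only on the double coset $\delta=\bW_Lv\bW_L$. We call the level sets of $v\mapsto c_v(z)$ the \emph{clusters} of $z$. After multiplying $y$ by a complex number close to $1$, different clusters have different real parts. Each cluster is then consecutive in the collection $(E_v(z'))_v$, for $z'\in Z$ near $z$. Let $\cC_\delta$ be the subcategory generated by the $E_v(z')$ with $v\in\delta$.

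\begin{lemma}\label{lem:orth}
If $\delta\neq\delta'$ lie in the same cluster, then $\cC_\delta$ and $\cC_{\delta'}$ are mutually orthogonal.
\end{lemma}

\begin{proof}
Call this statement $O(z)$. It is preserved by mutations inside a cluster. It is also preserved when one cluster is mutated past another, since this induces an equivalence on the subcategory generated by each cluster. So $O(z)$ does not depend on the choices made, and it is constant along paths on which the clusters do not change. It holds at real points by \eqref{eq:bruhat}.

Any $z$ can be joined to a real point by two complex lines, on each of which only one of $x,y$ varies. Removing finitely many points leaves a complex line connected. By symmetry, it therefore suffices to show that $O(z)$ is equivalent to $O(z_t)$, where $z_t=(x+tx_1,y)$, $x_1\in\fa$, and $t\neq0$ is small.

Write $c_v(z_t)=c_v(z)+ta_v$. Each cluster $J$ of $z$ splits into subclusters according to the value of $a_v$. We claim that their subcategories are mutually orthogonal, which gives the equivalence.

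Let $t$ run around a small circle, and translate this loop by a much smaller general vector, so that it lies in $Z$. The loop is contractible in $\ft^{\mathrm{reg}}\times\ft^{\mathrm{reg}}$. By Proposition \ref{prop:flat}, the braid traced out by the $c_v$ fixes our collection. On $J$, this braid is the full twist multiplied by braids inside the subclusters. The full twist acts on an exceptional collection as the Serre functor or its inverse \cite{Bon89}. Hence the Serre functor of the category generated by $J$ stabilizes the subcategory of each subcluster. These subcategories are semiorthogonal, so Serre duality makes them orthogonal.
\end{proof}

Thus the $\cC_\delta$ form a semiorthogonal decomposition, which is preserved by transport near $z$.

\subsection{Computing the Dimension}

Let $n$ run over representatives of $\bW_L$ in $\norm_\bL(\bT)$, and put
\[Y^L(n)=\{g\sU\in\bL/\sU\mid g^{-1}F(g)\in\sU n\sU\},\qquad R=\bigoplus_{n,i}H^i_c(Y^L(n)).\]
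Every irreducible $L$-module occurs in $R$ by \cite[7.7]{DL76}. Each element of $W$ has a representative in $N$ normalizing $\bT$ and $\bB_L$, so the character of $R$ is $N$-stable.

\begin{proposition}\label{prop:dim}
We have $\dim\End_G(\HH\otimes_LR)=|W|\dim\End_L(R)$.
\end{proposition}

\begin{proof}
Choose $x\in V^\circ$ and $y\in\ov{V^\circ}$ in general position, where the bar denotes complex conjugation. Thus $\phi x=\zeta x$ and $\phi y=\zeta^{-1}y$. Let $\rho$ be a small real $\phi$-fixed vector in the span of the coroots of $\bL$ that is strictly dominant for $\bB_L$, and write $x^+=x+\rho$. Fix two of the representatives, $n$ and $n'$, and a character $\vartheta$ of $\bT^{n'F}$. Let $\cL$ be the corresponding $n'F$-stable local system.

\emph{(1) An autoequivalence.} Define $\Psi\colon\cC(x^+,y^+)\to\cC(x^+,y^+)$ in three steps. First apply $F_*$. Next convolve on the left with the constant sheaf on $\sU n\sU$, and on the right with the Verdier dual of the standard kernel on $\bB_Ln'^{-1}\bB_L$. Each of these convolutions is a translation followed by a transport in which only $\rho$ moves. Finally, transport along
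\[\big((e^{i\theta}x)^+,(e^{-i\theta}y)^+\big),\qquad\theta\text{ decreasing from $2\pi/d$ to }0.\]
The crossings on this path are clockwise on the left and counterclockwise on the right. Hence $\Psi(c)=\mathcal K*F_*c*\mathcal K'$, with the following kernels. The kernel $\mathcal K$ is the $!$-convolution of the constant sheaves defining $Y_x\times_LY^L(n)$. The kernel $\mathcal K'$ is, after the inversion $g\mapsto g^{-1}$, the Verdier dual of the one defining the $\vartheta$-part of $Y_{\bar y}\times_LY^L(n')$. Here we have used the analogue of \eqref{eq:trans} for $\bT\leqslant\bL$, and the fact that convolution over flag varieties commutes with duality.

\emph{(2) Its trace.} Let $\Tr(\Psi)$ be the total Hochschild homology of the category with coefficients in $\Psi$. The stack $\bU_{x^+}\backslash\bG/\bP_{y^+}$ has finitely many points, all with unipotent stabilizers. By the K\"unneth formula, the category of kernels is therefore the tensor product of the categories on the two factors. The functor $c\mapsto A\otimes R\Gamma_c(A'\otimes c)$, with kernel $A\boxtimes A'$, has trace $R\Gamma_c(A\otimes A')$. So the trace of any kernel functor is the compactly supported cohomology of the restriction of its kernel to the diagonal.

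For $\Psi$, this is the cohomology of $\mathcal K\boxtimes\mathcal K'$ on the quotient by $\bU_{x^+}\times\bP_{y^+}$ of
\[\{(\kappa,h,\kappa')\in\bG^3\mid h=\kappa F(h)\kappa'\}.\]
By Lang's theorem, $(g,g')\mapsto(g^{-1}F(g),\,g^{-1}g',\,F(g')^{-1}g')$ identifies this variety with $G\backslash(\bG\times\bG)$. The Lang map is \'etale and the flag variety is proper, so the dual kernel gives the dual cohomology. Thus
\begin{equation}\label{eq:tr}
\Tr(\Psi)\cong\Hom_G\big(H_c^*(Y_{\bar y}\times_LY^L(n'))_\vartheta,\ H^*_c(Y_x\times_LY^L(n))\big).
\end{equation}
Both $Y_x$ and $Y_{\bar y}$ are isomorphic to $Y$. So the sum of $\dim\Tr(\Psi)$ over all $(n,n',\vartheta)$ is $\dim\End_G(\HH\otimes_LR)$.

\emph{(3) Decomposing the trace.} The function $c_v(e^{i\theta}x,e^{-i\theta}y)$ does not depend on $\theta$. So the paths in (1) only cause mutations inside clusters, and Lemma \ref{lem:orth} gives $\Psi(\cC_\delta)=\cC_{F(\delta)}$, where $F(\delta)$ lies in the same cluster as $\delta$. Compute the Hochschild complex using objects that lie in the various $\cC_\delta$. By semiorthogonality and Lemma \ref{lem:orth}, a term
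\[\Hom(A_0,A_1)\otimes\dots\otimes\Hom(A_j,\Psi A_0)\]
is acyclic unless all the $A_i$ and $\Psi A_0$ lie in the same $\cC_\delta$. Therefore
\[\Tr(\Psi)\cong\bigoplus_{F(\delta)=\delta}\Tr(\Psi|_{\cC_\delta}).\]

If $F(\delta)=\delta$, then $\bL\delta\bL$ contains some $g\in G$ by Lang's theorem. The group $\bL\cap{}^g\bL$ contains a maximal torus, so $\bS$ and ${}^g\bS$ commute. By maximality they are equal. Hence the $F$-stable double cosets are the cosets $v\bW_L$ given by the elements of $W$.

Each of these is a cluster by itself. Indeed, if $c_w=c_v$ on all of $V\times\ov V$, then taking $x=\ov{vy}$ and applying the Cauchy--Schwarz inequality gives $wy=vy$. Hence $w\in v\bW_L$.

\emph{(4) The contribution of $\delta=v\bW_L$.} Move $y$ within the connected subset of $\ov{V^\circ}$ where the clusters are the general ones. The transport functors commute with $\Psi$, and the decomposition into clusters changes by mutations. The mutation functors also commute with $\Psi$, since $\Psi$ is an equivalence stabilizing the subcategory of each cluster. So $\Tr(\Psi|_{\cC_\delta})$ does not change, and we may take $y$ close to $v^{-1}\bar x$. Now translate on the right by a representative of $v$ in $N$ that normalizes $\bT$ and $\bB_L$. This reduces us to the case where $\delta=\bW_L$ and $y$ is close to $\bar x$, with $(n',\vartheta)$ replaced by its conjugate under $v$.

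Put $x_s=\re x+is\operatorname{Im}x$ for $0\le s\le1$. At each point $(x_s,\bar x_s)$, the Cauchy--Schwarz inequality shows that $\bW_L$ is the first cluster. The Borel subgroups do not change along this segment. Comparing with the real point $s=0$, we see that $\cC_\delta$ consists of the complexes supported on $\bP_x$. These are the inflations of the objects $c$ of the corresponding category for $\bL$.

Averaging the inflation of $c$ to $\bL\bU_j$ on the left over $\bU_{j-1}$ gives the inflation of $c$ to $\bU_{j-1}\bL\bU_j$. Averaging the inflation of $c$ to $\bU_{j-1}\bL$ on the right over $\bU_j$ gives the same object, functorially in $c$. So the last step of $\Psi$ takes the inflation of $c$ to the inflation of $c$. Hence $\Psi|_{\cC_\delta}$ is the functor $\Psi$ formed for $\bL$. Applying \eqref{eq:tr} to $\bL$ and summing over $(n,n',\vartheta)$, we find that each of the $|W|$ cosets contributes $\dim\End_L(R)$.
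\end{proof}

\begin{theorem}\label{thm:endinline}
Assume \eqref{eq:ext}. Then $\End_G(\HH_\la)$ has dimension $|W_\la|$, and any lifts to $\fB_\la$ of the elements of $W_\la$ form a basis of it. Further, $\Hom_G(\HH_\la,\HH_\mu)=0$ unless $\la$ and $\mu$ are $N$-conjugate.
\end{theorem}

\begin{proof}
Let $b_w$ lift $w\in W_\la$. By Proposition \ref{prop:trace}, the matrix $(\tau(b_wb_{w'}^{-1}))$ is congruent to the identity modulo $\fm$. So the $b_w$ act linearly independently, and $\dim\End_G(\HH_\la)\geq|W_\la|$.

Write $\HH\otimes_LR=\bigoplus_\la\HH_\la^{\oplus m_\la}$. The multiplicities $m_\la$ are positive and constant on $N$-orbits, and $\sum m_\la^2=\dim\End_L(R)$. The pairs of conjugate characters contribute at least
\[\sum_\la m_\la^2\,[W:W_\la]\,|W_\la|=|W|\dim\End_L(R)\]
to $\dim\End_G(\HH\otimes_LR)$. By Proposition \ref{prop:dim}, equality holds throughout and no other pair contributes.
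\end{proof}

By Clifford theory, $\wh N$ now spans $\End_G(\HH)$, which has dimension $\sum_\la|W|\la(1)^2=|N|$. Since $\wh N$ preserves degrees, this proves Theorem \ref{thm:end}.

\section{The Hecke Algebras and Their Deformation}\label{sec:hecke}

From now on, $\bG$ is simple and $G$ is quasisimple.

\subsection{The Parameters}

Fix a hyperplane $H$ and $\la\in\irr(L)$. Let $e=|W_H\cap W_\la|$, and let $\sigma_H$ be the positive generator of $\wh N_{H,\la}/L\cong\Z$. We use the same symbol for any of its images in $\fB_\la$.

Let $\Lambda'$ be one of the $e$ extensions of $\la$ to $N_{H,\la}$. Apply Theorem \ref{thm:endinline} to $\bL_H$. It shows that $\sigma_H$ has a minimal polynomial of degree $e$ on $\Hom_L(V_{\Lambda'},H^*_c(Y^H))$. Write $\sigma_H^e$ as a combination of $1,\dots,\sigma_H^{e-1}$, multiply by $\sigma_H^{-j}$, and apply Proposition \ref{prop:trace}. This shows that the polynomial has coefficients in $\cO$ and is congruent to $X^e-1$. By Hensel's lemma, it has a unique root
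\[u(H,\Lambda')\in1+\fm.\]
By transport of structure, the function $u$ is $\Gamma\times\gal$-equivariant, where $\Gamma$ acts trivially on $K$.

Let $\omega\in K$ be a primitive $e$th root of unity. Let $\Lambda_j$ be the product of $\Lambda|_{N_{H,\la}}$ with the linear character $\sigma_H\mapsto\omega^j$. By \eqref{eq:trans} and the K\"unneth formula,
\begin{equation}\label{eq:rel}
\prod_{j=0}^{e-1}\big(\sigma_H-\omega^ju(H,\Lambda_j)\big)=0\quad\text{on }\HH_\la.
\end{equation}

\begin{lemma}\label{lem:unram}
If $e>1$, then $u(H,\Lambda')\in1+\ell\cO$.
\end{lemma}

\begin{proof}
Write $\la=\nu\times\la_0$ as before. A nontrivial element of $W_H$ fixes $\nu$, so $\nu$ is trivial on $D\cap\bL_H'$ by Lemma \ref{lem:D}(b). Hence $\nu$ extends to a linear character of $(\bL_H/\bL_H')^F$ of $\ell$-power order. Compose it with the natural map $Y^H\to(\bL_H/\bL_H')^F$. Multiplication by the resulting locally constant function is an automorphism of $H^*_c(Y^H)$ that twists the action of $\wh N_H$ by $\nu^{\pm1}$. So we may assume that $\nu=1$.

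Then $\Lambda'$ is a character of the $\ell'$-group $N_{H,\la}/D$, and it is fixed by the inertia subgroup of $\gal$. By equivariance, so is $u(H,\Lambda')$. This number therefore lies in an unramified extension of $\Q_\ell$.
\end{proof}

\subsection{The Family}

Let $\cR=\cO\langle t\rangle$ be the $\fm$-adic completion of $\cO[t]$, and let $\cA=K\otimes_\cO\cR$. The ring $\cA$ is a principal ideal domain, and its maximal ideals come from the points of the closed unit disc. Its unit group is $K^\times\times\cA_1$, where $\cA_1=1+t\fm\cR$ is uniquely divisible by every integer prime to $\ell$. Put
\[u_t(H,\Lambda')=1+t\,\big(u(H,\Lambda')-1\big)\in\cA_1.\]
Let $\cH_\la$ be the quotient of $\cR\fB_\la$ by all the relations \eqref{eq:rel}, with $u_t$ in place of $u$. At $t=0$ it specializes to $\cO W_\la$, and modulo $\fm$ it becomes $k[t]W_\la$. At $t=1$ it acts on $\HH_\la$.

We use three results on the Hecke algebra \cite{BMR98} of a reflection group $W^\circ$ defined over $\Q(\zeta)$, with relations $\prod_j(\sigma_H-\omega^ju_{H,j})=0$.
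\begin{enumerate}[label=(H\arabic*)]
\item The generic algebra is free of rank $|W^\circ|$. This is the Brou\'e--Malle--Rouquier freeness theorem; see \cite{Eti17,Tsu20} and the references there.
\item A specialization to a field of characteristic zero is semisimple if the $u_{H,j}$ generate a torsion-free group \cite[Theorem 3.5]{Rou08}.
\item The generic algebra splits over $\Q(\zeta)(u_{H,j}^{1/m})$ \cite[Corollary 4.8]{Mal99}.
\end{enumerate}

\begin{lemma}\label{lem:char}
Let $W_1\leqslant W$, and let $a$ be a $W_1$-invariant function from the hyperplanes to $\cA_1$. Then some homomorphism $\pi_1(V^\circ/W_1)\to\cA_1$ sends each positive local generator $\sigma_H$ to $a(H)$.
\end{lemma}

\begin{proof}
Take an orbit of hyperplanes and the product of linear forms over $\Q(\zeta)$ defining them. The group $W_1$ multiplies this product by roots of unity in $\Q(\zeta)$, so its $m$th power is invariant. The winding number of that power is a homomorphism to $\Z$. It takes the value $m/|W_1\cap W_H|$ on $\sigma_H$ for $H$ in the orbit, and $0$ on the other generators. The result follows since $\cA_1$ is uniquely $m$-divisible.
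\end{proof}

\begin{proposition}\label{prop:family}
\begin{enumerate}[label=(\alph*)]
\item The algebra $\cH_\la$ is $\cR$-free of rank $|W_\la|$, and $\cA\cH_\la$ is separable over $\cA$. The fiber of $\cA\cH_\la$ at $t=1$ is $\End_G(\HH_\la)$.
\item For each $\eta\in\irr_{\ell'}(W_\la)$, there is an $\cA\cH_\la$-module $\eta_t$, free of finite rank over $\cA$, whose fiber $\eta_0$ affords $\eta$. It is unique up to isomorphism, and all its fibers are absolutely irreducible. Different $\eta$ give nonisomorphic fibers.
\item Let $\chi\in\irr(G)$ be the constituent of $\HH_\la$ with multiplicity space $\eta_1$. Then $\chi(1)$ has the same $\ell$-part as $[G:L]\,\la(1)\eta(1)/|W_\la|$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $W^\circ\lhd W_\la$ be the subgroup generated by the reflections in $W_\la$. The group $\fB^\circ=\pi_1(V^\circ/W^\circ)$ is generated by the $\sigma_H$. By Lemma \ref{lem:char}, we may twist by a character of $\fB_\la$ so that each relation with $e=1$ becomes $\sigma_H=1$, while the others are unchanged. The quotient of $\cR\fB^\circ$ by the relations is then a Hecke algebra $\cH^\circ$ of $W^\circ$. The set of relations is stable under $\fB_\la$, so $\cH_\la$ is a crossed product of $\cH^\circ$ with $W_\la/W^\circ$. Freeness now follows from (H1).

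At every point of the disc, Lemma \ref{lem:unram} shows that the parameters of $\cH^\circ$ lie in $1+\ell\ov\Z_\ell$. This group is torsion-free because $\ell$ is odd. By (H2), all fibers of $\cA\cH^\circ$ are semisimple, and hence so are those of $\cA\cH_\la$. This gives separability. The last assertion follows from Theorem \ref{thm:endinline} by comparing dimensions.

(b) By separability, the space of homomorphisms between two $\cA$-free modules is $\cA$-free and commutes with passage to fibers. This gives everything except existence.

Consider the generic Hecke algebra of $W^\circ$ over $K[u_{H,j}^{\pm1/m}]$, restricted to the open set where it is separable. It is generically split by (H3), and the base is regular. So it is a product of endomorphism algebras of vector bundles. The $u_t$ have $m$th roots in $\cA_1$, and pulling back shows that $\cA\cH^\circ$ is a product of matrix algebras.

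Let $\eta^\circ\in\irr(W^\circ)$ lie under $\eta$, let $\eta_t^\circ$ be the corresponding module, and let $W_1$ be the inertia group of $\eta^\circ$ in $W_\la$. By uniqueness, $\eta^\circ_t$ is stable under $\pi_1(V^\circ/W_1)$. The obstruction to extending it lies in
\[H^2(W_1/W^\circ,K^\times)\times H^2(W_1/W^\circ,\cA_1).\]
By Lemma \ref{lem:char}, the $\cA_1$-component of $\det\eta_t^\circ$ extends to $\pi_1(V^\circ/W_1)$. So the second component of the obstruction is killed by $\eta^\circ(1)$. This degree is prime to $\ell$, so the second component vanishes. Thus $\eta^\circ_t$ has a projective extension with a constant factor set. Tensor it with the projective $K$-representation of $W_1/W^\circ$ that gives the Clifford correspondent of $\eta$ at $t=0$, and induce to $\fB_\la$. The result is $\eta_t$.

(c) By Nakayama's lemma, the $\cR$-module $\cH_\la/[\cH_\la,\cH_\la]$ is generated by lifts of representatives of the conjugacy classes of $W_\la$. By separability, its rank equals its dimension at $t=0$, which is the number of these classes. So it is free on those lifts. Hence the standard symmetrizing form of $kW_\la$ lifts to a trace on $\cH_\la$, and this trace is again symmetrizing.

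Let $s(t)\in\cA$ be the Schur element of $\eta_t$ for this form. It vanishes nowhere, since all fibers are semisimple. So it is a unit of $\cA$, and $s(0)$ and $s(1)$ have the same valuation.

Two symmetrizing forms on an $\cO$-order differ by a central unit, so their Schur elements have equal valuations. At $t=0$, the standard form has Schur element $|W_\la|/\eta(1)$. At $t=1$, the form $\tau$ is symmetrizing by Proposition \ref{prop:trace}. Since $\chi$ occurs in a single degree, the corresponding Schur element is $\pm[G:L]\la(1)/\chi(1)$. Comparing valuations gives (c).
\end{proof}

\section{The Bijection}\label{sec:bij}

\begin{theorem}\label{thm:bij}
Assume that $\ell\nmid[G:N]$. Then there is a $\ov\Gamma\times\gal$-equivariant injection $\irr_{\ell'}(N)\to\irr_{\ell'}(G)$ such that each character is linked to its image under $\ov\Gamma$.
\end{theorem}

\begin{proof}
\emph{(1) The injection.} Let $\psi\in\irr_{\ell'}(N)$. Write its complex conjugate as $\bar\psi=\Ind_{N_\la}^N(\Lambda\eta)$ with $\eta\in\irr_{\ell'}(W_\la)$, and form the $\cA\wh N$-module
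\[\rho_t=\Ind_{\wh N_\la}^{\wh N}(V_\Lambda\otimes\eta_t).\]
Then $\rho_0=V_\psi^*$. By Theorem \ref{thm:endinline} and Proposition \ref{prop:family}, there is a unique $\chi\in\irr(G)$ whose isotypic component in $\HH$ is $V_\chi\otimes\rho_1$, and the map $\psi\mapsto\chi$ is injective. By Proposition \ref{prop:family}(c), the degree $\chi(1)$ has the same $\ell$-part as $[G:N]\psi(1)$. So $\chi\in\irr_{\ell'}(G)$.

\emph{(2) Equivariance.} Call an $\cA\wh N$-module $\rho$, free of finite rank over $\cA$, \emph{admissible} if the defining relations of $\cH_\la$ hold on $\Hom_L(V_\Lambda,\rho)$ for every $\la$. This does not depend on the choice of the extensions $\Lambda$. Indeed, another choice rescales $\sigma_H$ by a power of $\omega$ and permutes the factors in \eqref{eq:rel} accordingly. By Proposition \ref{prop:family}(b), the module $\rho_t$ is the unique admissible module with fiber $V_\psi^*$ at $t=0$.

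Let $\wh\Gamma\times\gal$ act on $\cA$ through $\gal$, fixing $t$. Since $u$ is equivariant, twisting by an element $\alpha$ of this group preserves admissibility. So $\alpha$ takes the family of $\psi$ to the family of $\alpha\psi$. As $\alpha$ also acts on $\HH$, the map $\psi\mapsto\chi$ is equivariant.

\emph{(3) The obstruction to linking.} Let $\wh\Sigma$ be the common stabilizer of $\chi$ and $\psi$ in $\wh\Gamma\times\gal$. Let $\mathcal E$ be the group of pairs $(\alpha,f)$, where $\alpha\in\wh\Sigma$ and $f$ is an $\alpha$-semilinear automorphism of $V_\chi\otimes\rho_t$ that intertwines the action of $G\times\wh N$ with its twist by $\alpha$. By (2), $\mathcal E$ is an extension of $\wh\Sigma$ by $\cA^\times$.

The pairs $(\ad(\hat n),(n,\hat n))$ and $(\wh F,\mathrm{id})$ generate a normal subgroup $\mathcal I$ of $\mathcal E$. An element of $\mathcal I\cap\cA^\times$ is the action of $(z,z)$ for some $z\in\zen(G)$. This scalar does not depend on $t$, and it equals $1$ at $t=1$ by \eqref{eq:inner}. So $\mathcal I\cap\cA^\times=1$. Hence $\mathcal E/\mathcal I$ defines a class
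\[\kappa\in H^2(\ov\Sigma,\cA^\times),\qquad\text{where }\ov\Sigma=\wh\Sigma/\langle\ad(\wh N),\wh F\rangle\text{ is finite.}\]
Write $\kappa(0),\kappa(1)\in H^2(\ov\Sigma,K^\times)$ for its specializations.

Suppose that $\kappa(0)=1$. Then $\wh\Sigma$ acts on $V_\chi\otimes V_\psi^*$, with $\wh F$ acting trivially and $\ad(\hat n)$ acting as $(n,n)$. In particular, the pure braids act trivially. So the action factors through the stabilizer in $\ov\Gamma\times\gal$, and $\chi$ and $\psi$ are linked.

\emph{(4) The obstruction vanishes.} By \eqref{eq:inner}, the action of $\wh\Sigma$ on $V_\chi\otimes\rho_1\subseteq\HH$ gives $\kappa(1)=1$. For $a\in\cA^\times$, we have $a(0)/a(1)\in1+\fm$. So $\kappa(0)=\kappa(0)/\kappa(1)$ lies in the image of $H^2(\ov\Sigma,1+\fm)$. As $1+\fm$ is a $\Z_\ell$-module, $\kappa(0)$ has $\ell$-power order.

On the other hand, fix a $K$-basis of $V_\chi\otimes V_\psi^*$. By Lemma \ref{lem:D}(d), the linear character $n\mapsto\det(n,n)$ of $N$ has order $j$ prime to $\ell$. At $t=0$, the map $(\alpha,f)\mapsto\det(f)^j$ is a crossed homomorphism to $K^\times$. It is trivial on $\mathcal I$, and it raises scalars to the power $j\chi(1)\psi(1)$. So $\kappa(0)$ is killed by this integer, which is prime to $\ell$. Hence $\kappa(0)=1$.
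\end{proof}

By \cite[Theorem 5.14]{Mal07}, we have $\norm_G(P)\leqslant N$ for some Sylow $\ell$-subgroup $P$ of $G$, unless $\ell=3$ and $G$ is one of
\begin{equation}\label{eq:exc}
\SL_3(q),\ q\equiv4,7;\qquad\SU_3(q),\ q\equiv2,5;\qquad\mathsf G_2(q),\ q\equiv2,4,5,7\pmod9.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main} outside the cases \eqref{eq:exc}]
We take $M=N$. This is a proper subgroup, since $D$ is a noncentral abelian normal subgroup of $N$. By the conjugacy of Sylow $d$-tori and Sylow's theorem in $N$, each element of $\aut(G)_P$ has the form $\ad(g)a$, where $a\in\ov\Gamma$ stabilizes $P$. Then $g\in\norm_G(P)\leqslant N$, and so $\aut(G)_P\leqslant\ov\Gamma$.

The McKay equality \cite{CS26}, applied to $G$ and to $N$, gives $|\irr_{\ell'}(G)|=|\irr_{\ell'}(N)|$. So the injection of Theorem \ref{thm:bij} is a bijection, and Lemma \ref{lem:linked} completes the proof.
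\end{proof}

\section{Remaining Cases for $\ell=3$}\label{sec:three}

Let $\ell=3$ and let $G$ be as in \eqref{eq:exc}. Here $P\cong3^{1+2}$ and $D\cong3^2$. The group $N$ still contains a Sylow $3$-subgroup, so Theorem \ref{thm:bij} applies. We take $M=\norm_G(P)$, so that $\irr_{3'}(M)=\irr(M/P')$.

For $G=\SL_3(q)$ or $\SU_3(q)$, we have $M/P'\cong3^2{:}Q_8$. For $G=\mathsf G_2(q)$, the group $M$ lies in $\norm_G(\zen(P))=\SL_3(q).2$ or $\SU_3(q).2$, and $M/P'\cong3^2{:}SD_{16}$. These cases were treated for the ordinary McKay condition in \cite[Section 3]{Mal08}. By \cite[Theorem B]{CS26}, there is an $\aut(G)_P$-equivariant bijection
\[\Omega\colon\irr_{3'}(G)\to\irr_{3'}(M).\]

Let $X$ be one of $G,N,M$, acted on by $\aut(G)$, $\ov\Gamma$, or $\aut(G)_P$, respectively. Call $\psi\in\irr(X)$ \emph{split} if it is fixed by $\gal$, and its stabilizer in the product of the acting group with $\gal$ acts semilinearly on $V_\psi$, compatibly with $X$ and with each $\ad(x)$ acting as $x\in X$.

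If $\chi\in\irr(G)$ is linked under $\ov\Gamma$ to a split character $\psi$ of $N$, then $\chi$ is split. Indeed, the stabilizer acts on $V_\chi\cong\Hom_N(V_\psi^*,V_\chi\otimes V_\psi^*)$, and this action extends to the inner automorphisms of $G$. Moreover, split characters of $G$ and $M$ with the same stabilizer in $\aut(G)_P$ are linked, by taking the tensor product of the two actions. By Lemma \ref{lem:linked}, the next result therefore completes the proof of Theorem \ref{thm:main}.

\begin{proposition}
All members of $\irr_{3'}(G)$ and of $\irr_{3'}(M)$ are split.
\end{proposition}

\begin{proof}
We will use that $\GL_2(3)$ embeds in $\GL_2(\Z_3)$, as $\sqrt{-2}\in\Z_3$.

Let $G=\SL_3(q)$ or $\SU_3(q)$. The group $\aut(G)_P$ maps to $\aut(3^2{:}Q_8)=3^2{:}\GL_2(3)$. Each of the six irreducible characters of $3^2{:}Q_8$ extends to a $\Q_3$-representation of its stabilizer in this group:
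\begin{itemize}
\item the linear characters extend with values $\pm1$, the nontrivial ones to $3^2{:}SD_{16}$;
\item the character of degree $2$ extends by the embedding above;
\item the character of degree $8$ extends inside the permutation module on nine points.
\end{itemize}
So all six are split, and $|\irr_{3'}(G)|=6$.

The quotient $N/L_0\zen(G)$ is generalized dihedral of order $18$. It has two linear characters, which factor through $W\cong S_3$, and four characters of degree $2$. Each of these six characters is afforded by a rational representation of a quotient $S_3$ of $N$ that is preserved by its stabilizer in $\ov\Gamma$. Since $\aut(S_3)=S_3$, all six are split. By Theorem \ref{thm:bij}, so are the six members of $\irr_{3'}(G)$.

Now let $G=\mathsf G_2(q)$. The group $3^2{:}SD_{16}$ has trivial center and only inner automorphisms, because $SD_{16}$ is self-normalizing in $\GL_2(3)$. Its nine irreducible characters are afforded over $\Q_3$. So they are split, and $|\irr_{3'}(G)|=9$.

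We have $N/L_0=D\rtimes W$, where $W$ is dihedral of order $12$ and acts on $D$ as a Borel subgroup of $\GL_2(3)$. This subgroup is self-normalizing and contains $-1$. Hence every automorphism of $N/L_0$ that preserves $D$ is induced by a unique element of $N/L_0$. This gives a homomorphism $\ov\Gamma\to N/L_0$ extending the natural map on $N$. The group $N/L_0$ has a quotient $S_3\times S_3$, whose nine irreducible representations are rational and have degree prime to $3$. Their inflations to $N$ are therefore split. By Theorem \ref{thm:bij}, so are the nine members of $\irr_{3'}(G)$.
\end{proof}

\end{document}
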